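# The lifting property and property FD for cubulated hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. We prove that its full group C\*-algebra has the lifting property, and that representations with finite image are dense in its unitary dual. We deduce both properties for right-angled Artin groups on graphs without induced squares, answering a question of Fournier-Facio and Willett. The proof extends Kapovich's realization of weights satisfying switch conditions to positive kernels on a hierarchy of group splittings.

## 1. Introduction

Let Γ be a countable group with full group C\*-algebra $C^*(\Gamma)$.

* Γ has the **lifting property (LP)** if every unital completely positive (ucp) map from $C^*(\Gamma)$ to a quotient $B/J$ of a unital C\*-algebra lifts to a ucp map into $B$. This implies Kirchberg's local lifting property (LLP).
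* Γ has **property FD** of Lubotzky and Shalom [LS] if every positive definite function on Γ is a pointwise limit of positive definite functions factoring through finite quotients. This implies that $C^*(\Gamma)$ is residually finite-dimensional (RFD).

All four properties pass to subgroups. See [FW] for background.

**Previous results.** The LP holds for amenable groups (Choi–Effros) and free groups (Kirchberg). Property FD was proved for free and surface groups in [LS], for virtually fibred hyperbolic 3-manifold groups in [BT], and for limit groups in [GST].

The strongest results I know are those of Fournier-Facio and Willett [FW]. They prove LP and FD for finitely generated 3-manifold groups, virtually free-by-cyclic groups, limit groups, several classes of one-relator groups, and right-angled Artin groups on chordal graphs. They ask whether right-angled Artin groups on graphs without induced squares are (L)LP and (R)FD, and note that this is open even for the pentagon [FW, Question 1.7].

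In the other direction, $F_2\times F_2$ is not RFD, by the refutation of the Connes embedding problem [JNVWY, Oz]. Two recent preprints [P1, P2] show that it fails the LLP.

**New results.** Call a group *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex.

**Theorem A.** *Every cubulated hyperbolic group has the LP and property FD.*

This covers cocompact arithmetic lattices of simplest type in $SO(n,1)$ for every $n$ (Bergeron–Haglund–Wise), finitely presented $C'(1/6)$ groups (Wise), random groups at density below $1/6$ (Ollivier–Wise), and hyperbolic Coxeter groups (Niblo–Reeves). The names refer to the cubulations. All groups in the list from [FW] have vanishing second $\ell^2$-Betti number, whereas lattices in $SO(4,1)$ do not.

**Theorem B.** *If a finite graph Θ has no induced square, then the right-angled Artin group $A_\Theta$ has the LP and property FD.*

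An induced square gives a subgroup $F_2\times F_2$. Together with the negative results above, Theorem B therefore shows that, for $A_\Theta$, each of LP, LLP, FD and RFD is equivalent to the absence of induced squares.

**Corollary C.**

1. *The groups in Theorems A and B are very flexibly stable in operator norm: every finite-dimensional asymptotic unitary representation is asymptotic to a sequence of compressions of finite-dimensional unitary representations.*
2. *If Γ is a cubulated cocompact lattice in $\mathbf G=SO(n,1)$, then every unitary representation of $\mathbf G$ is weakly contained in $\bigoplus L^2(\mathbf G/\Gamma')$, where Γ′ ranges over the finite-index subgroups of Γ.*

**Method.** Kapovich [Ka] realizes local data on a tree by a finite graph, giving an explicit form of ideas of Bowen and Elek. Local patterns carry weights satisfying a linear *switch condition* at each edge. One approximates the weights by rational ones, clears denominators, and glues copies of the patterns along matchings.

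We apply this scheme to the Bass–Serre trees of a hierarchy, with positive kernels on the vertex groups as local data. The new difficulty is that the edge groups are infinite. There are then infinitely many switch conditions, and induction solves them only approximately. Sections 4 and 5 turn approximate solutions into exact ones, which gives the LP. Section 6 reduces to finitely many conditions and applies Kapovich's construction, which gives FD.

## 2. Group-theoretic preliminaries

Quasiconvex subgroups of a hyperbolic group are hyperbolic and closed under finite intersections. A subgroup of a quasiconvex subgroup is quasiconvex in it if and only if it is quasiconvex in the ambient group. We also use the following results.

**(F1)** [Ag, HW] If a hyperbolic group acts properly and cocompactly on a CAT(0) cube complex, then its quasiconvex subgroups are separable. Moreover, some finite-index subgroup acts freely, with all hyperplanes of the quotient embedded and two-sided.

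**(F2)** [GMRS] If $C$ is quasiconvex in a hyperbolic group, then $C\cap gCg^{-1}$ is infinite for only finitely many double cosets $CgC$.

**(F3)** [Bo] If a hyperbolic group acts cocompactly on a tree with quasiconvex edge stabilizers, then the vertex stabilizers are quasiconvex.

**(F4)** ([Gi]; see also [MP, Theorem 1.1].) Let $Q,C$ be quasiconvex subgroups of a hyperbolic group, with $C$ malnormal. There is a finite set $\Phi\subset C\setminus Q$ such that $\langle Q,C'\rangle$ is quasiconvex for every finite-index subgroup $C'\le C$ containing $Q\cap C$ and disjoint from Φ.

Call a group *admissible* if it is torsion-free, hyperbolic, and all its quasiconvex subgroups are separable. Quasiconvex subgroups of admissible groups are admissible. **Until Section 7, $G$ denotes an admissible group.**

A *qc $G$-set* is a countable $G$-set with quasiconvex stabilizers. A $G$-set is *cofinite* if it has finitely many orbits. It is *malnormal* if $G_e\cap G_f=1$ whenever $e\ne f$. A *window* in a cofinite $G$-set $I$ is a symmetric, invariant, cofinite subset of $I\times I$ containing the diagonal. Equivariant families are always constructed by making choices at orbit representatives and translating.

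Fix a Cayley graph of $G$ and a cofinite qc $G$-set $I$. For $i\in I$ with orbit representative $i_0$, put
$$\Lambda_i=\{g\in G:gi_0=i\}.$$
These cosets are uniformly quasiconvex, $\Lambda_{gi}=g\Lambda_i$, and each ball meets $\Lambda_i$ for only finitely many $i$. Hence an invariant set of pairs $(i,j)$ is cofinite exactly when $d(\Lambda_i,\Lambda_j)$ is bounded on it.

**Lemma 2.1.** *An invariant subset of $I^3$ is cofinite if its three projections to $I^2$ are cofinite.*

*Proof.* The three cosets of a triple are at uniformly bounded distance from each other. For each two of them, choose a point near both. Each side of the resulting geodesic triangle stays near one of the cosets, so a centre of the triangle is uniformly near all three. After translating that centre to the identity, only finitely many triples are possible. ∎

## 3. Kernels

Let $B$ be a unital C\*-algebra. *Modules* are Hilbert $B$-modules, and all operators, including isometries, are adjointable. For property FD alone one may take $B=\mathbb C$ throughout.

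A *bundle* over a $G$-set $I$ is a family of modules $(E_i)$ with unitaries $g:E_i\to E_{gi}$ compatible with multiplication in $G$. A *kernel* is a family of operators $K(i,j):E_j\to E_i$ such that
$$K(j,i)=K(i,j)^*,\qquad K(gi,gj)=gK(i,j)g^{-1}.$$
It is *normalized* if $K(i,i)=1$ for all $i$. It is *positive* if the matrix $K_F=[K(i,j)]_{i,j\in F}$ is positive for each finite $F$. The identity kernel is $\mathbf 1(i,j)=\delta_{ij}$. Two kernels are *ε-close* on a set of pairs if their entries there differ by at most ε in norm.

A *realization* is a module $H$ with a unitary representation π of $G$, together with operators $V_i:E_i\to H$ satisfying $\pi(g)V_i=V_{gi}g$. Its Gram kernel
$$\operatorname{Gr}V(i,j)=V_i^*V_j$$
is positive. Conversely, every positive kernel has a realization: separate and complete the algebraic direct sum of the $E_i$ for the form $\sum\langle x_i,K(i,j)y_j\rangle$.

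A bundle has *finite type* if $B=\mathbb C$, each $E_i$ is finite-dimensional, and $G_i$ acts on $E_i$ with finite image. A kernel on such a bundle is *periodic* if it has a realization in a finite-dimensional representation with finite image. Periodic kernels form a convex cone.

We prove the following two properties together, by induction along a hierarchy.

> **(U)** For every cofinite qc $G$-set $I$, finite $F\subset I$ and $\varepsilon>0$, there are a finite $F'\subset I$ and $\delta>0$ with the following property. For every $B$ and every bundle over $I$, each normalized kernel with $K_{F'}\ge-\delta$ is ε-close on $F\times F$ to a positive normalized kernel.

> **(P)** Every positive kernel on a bundle of finite type over a cofinite qc $G$-set is a pointwise limit of periodic kernels.

The trivial group has both properties. For (U), use $(K_F+\delta)/(1+\delta)$ and extend by $\mathbf 1$. In general, (U) extends to qc $G$-sets that are not cofinite: apply it to $GF$ and extend by $\mathbf 1$.

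**Lemma 3.1.** *Suppose $G$ has (U), and let Ω be a window in a cofinite qc $G$-set $I$. There is $c>0$ such that, for every $B$, every bundle, and every kernel $D$ whose entries on Ω have norm at most $1$, the kernel $c\mathbf 1+D$ agrees on Ω with a positive kernel.*

*Proof.* Choose a finite $F$ with $\Omega\subset G(F\times F)$. Let $F'\supset F$ be given by (U) for $\varepsilon=1/2$. By separability there is a finite-index normal subgroup $N$ such that the equivariant map $\chi:I\to Q=N\backslash I$ is injective on $F'$. Put $m=|Q|$.

First suppose that $D$ has zero diagonal. On the bundle $E_i\otimes\ell^2(Q)$ define a normalized kernel by
$$\widetilde K(i,j)=D(i,j)\otimes e_{\chi(j),\chi(i)}\qquad((i,j)\in\Omega,\ i\ne j),$$
and by zero off Ω. Here the $e_{a,b}$ are matrix units. Since χ is injective on $F'$, the matrix $\widetilde K_{F'}$ is a direct sum of identities and positive blocks
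$$\begin{pmatrix}1&D(i,j)\\D(i,j)^*&1\end{pmatrix}.$$
So (U) gives a realization by isometries $\widetilde V_i$ whose Gram kernel is $1/2$-close to $\widetilde K$ on Ω. Put
$$Z_ix=\sum_{b\in Q}\widetilde V_i(x\otimes\delta_b)\otimes\delta_{\{\chi(i),b\}},$$
where the last factor lies in the $\ell^2$-space of the set of subsets of $Q$. This is a realization of $E$ with $Z_i^*Z_i=m$.

For distinct $i,j$ with $(i,j)\in\Omega$, we have $\chi(i)\ne\chi(j)$. Thus $Z_i^*Z_j$ is the $(\chi(j),\chi(i))$ entry of $\widetilde V_i^*\widetilde V_j$, and is within $1/2$ of $D(i,j)$.

Repeat the construction on the off-diagonal error, rescaled, and sum the resulting geometric series. This gives a positive kernel equal to $2m\mathbf 1+D$ on Ω. For general $D$, treat the off-diagonal part in this way and add the positive diagonal kernel with entries $1+D(i,i)$. So $c=2m+1$ works. ∎

**Lemma 3.2.** *Suppose $G$ has (U) and (P). Let $K$ be a positive kernel on a bundle of finite type over a cofinite qc $G$-set. For every window Ω and $\eta>0$, the kernel $K+\eta\mathbf 1$ agrees on Ω with a periodic kernel.*

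*Proof.* Restrictions of kernels to Ω form a finite-dimensional real vector space. Consider the two convex cones of restrictions of positive kernels and of periodic kernels. By (P) they have the same closure, hence the same interior. By Lemma 3.1, $\mathbf 1$ is interior to the first cone, and therefore so is $K+\eta\mathbf 1$. ∎

Consequently, if $G$ has both properties, every sufficiently large $c$ works in Lemma 3.1 and gives a periodic kernel whenever the bundle has finite type.

## 4. Extension over malnormal families

### 4.1. Exact extension

Let $I$ and $\mathcal E$ be cofinite qc $G$-sets, with $\mathcal E$ malnormal. Let $(J_e)_{e\in\mathcal E}$ be an equivariant family of subsets of $I$ such that $\{(i,e):i\in J_e\}$ is cofinite.

**Lemma 4.1.** *There is a window Ω in $I$ with the following property. Every element of $\mathcal E$ is the first term of an enumeration $e_0,e_1,\dots$ of $\mathcal E$ for which each set*
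$$S_k=J_{e_k}\cap\bigcup_{l<k}J_{e_l}$$
*is finite and satisfies $S_k\times S_k\subset\Omega$.*

*Proof.* Choose $r$ with $d(\Lambda_i,\Lambda_e)\le r$ whenever $i\in J_e$. Given $e_0$, take $o\in\Lambda_{e_0}$ and enumerate $\mathcal E$, starting with $e_0$, in nondecreasing order of $d(o,\Lambda_e)$.

Let $e=e_k$, and fix a point $p\in\Lambda_e$ nearest to $o$. Suppose $i\in J_e\cap J_f$, where $f$ precedes $e$. Choose $x\in\Lambda_e$ and $y\in\Lambda_f$ within $r$ of $\Lambda_i$, and let $q\in\Lambda_f$ be nearest to $o$.

Consider the geodesic pentagon $p,x,y,q,o$. The sides $[p,x]$, $[x,y]$ and $[y,q]$ stay uniformly near $\Lambda_e$, $\Lambda_i$ and $\Lambda_f$ respectively. The other two sides lie in the ball of radius $d(o,p)$ about $o$. The standard estimate for nearest-point projection to a quasiconvex set gives
$$d(o,z)\ge d(o,p)+d(p,z)-O(1)\qquad(z\in[p,x]).$$
By thinness of the pentagon, there is a uniform constant $a$ such that every vertex $z\in[p,x]$ with $d(p,z)>a$ is within $a$ of $\Lambda_e$, and also within $a$ of $\Lambda_i\cup\Lambda_f$.

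The number of vertices $z\in G$ within $a$ of both $\Lambda_e$ and $\Lambda_f$ is at most a uniform constant $b$. Indeed, on these vertices the map $z\mapsto(z^{-1}e,z^{-1}f)$ takes values in a fixed finite set, and it is injective by malnormality.

So either $d(p,x)\le a+b+1$, or some vertex of $[p,x]$ within $a+b+1$ of $p$ is within $a$ of $\Lambda_i$. In both cases $d(p,\Lambda_i)\le R$ for a uniform $R$. Thus $S_k$ is finite, and $\Omega=\{(i,j):d(\Lambda_i,\Lambda_j)\le2R\}$ works. ∎

**Proposition 4.2.** *Let Ω be as in Lemma 4.1. Let $(E_i)$ and $(H_e)$ be bundles over $I$ and $\mathcal E$. Suppose that $Y_i^e:E_i\to H_e$, for $i\in J_e$, is an equivariant family with*
$$(Y_i^e)^*Y_j^e=\delta_{ij}\qquad(i,j\in J_e,\ (i,j)\in\Omega).$$
*Then there are a realization $U_i:E_i\to H$ and an equivariant family of isometries $w_e:H_e\to H$ such that $U_i=w_eY_i^e$ whenever $i\in J_e$, and $U_i=0$ if $i$ lies in no $J_e$.*

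*Proof.* A *chain* is a sequence $\gamma=(f_0,i_1,f_1,\dots,i_n,f_n)$, with $n\ge0$, such that
$$f_{k-1}\ne f_k,\qquad i_k\in J_{f_{k-1}}\cap J_{f_k},\qquad(i_k,i_{k+1})\notin\Omega.$$
Its weight is the ordered product
$$\operatorname{wt}(\gamma)=\prod_{k=1}^nY_{i_k}^{f_{k-1}}(Y_{i_k}^{f_k})^*:H_{f_n}\to H_{f_0},$$
which is the identity if $n=0$.

In an enumeration from Lemma 4.1, no interior term $f_k$ comes after both its neighbours, since then $(i_k,i_{k+1})\in\Omega$. Therefore:

$$\text{every interior term of a chain precedes the later of its two endpoints.}\tag{1}$$

Starting the enumeration at $e$, we see that the only chain from $e$ to $e$ is trivial. So chains do not repeat elements of $\mathcal E$. The sets $J_e\cap J_f$ with $e\ne f$ are finite by Lemma 4.1. With (1), this shows that only finitely many chains have given endpoints. Hence
$$L(e,f)=\sum_{\gamma:e\to f}\operatorname{wt}(\gamma)$$
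defines a normalized kernel on $(H_e)$. We claim that
$$(Y_i^e)^*L(e,f)=(Y_i^{e'})^*L(e',f)\qquad(i\in J_e\cap J_{e'}).\tag{2}$$

Call a chain *$i$-far* if it is trivial or $(i,i_1)\notin\Omega$. A chain from $e$ that is not $i$-far contributes zero to the left side of (2) unless $i_1=i$. If $i_1=i$, it has the form $(e,i,\gamma')$, where γ′ is an $i$-far chain starting at some $h\ne e$ with $i\in J_h$. Its contribution is then $(Y_i^h)^*\operatorname{wt}(\gamma')$, and every such γ′ occurs exactly once. So the left side equals
$$\sum_{h:\,i\in J_h}\ \sum_{\gamma:h\to f\text{ is }i\text{-far}}(Y_i^h)^*\operatorname{wt}(\gamma).$$
This does not depend on $e$, which proves (2).

Next we show that $L$ is positive. Fix an enumeration from Lemma 4.1. Suppose inductively that $W_0,\dots,W_{k-1}$ are isometries into a common module with $W_l^*W_m=L(e_l,e_m)$. No equivariance is required here. For each $i\in S_k$, choose $l<k$ with $i\in J_{e_l}$ and put $A_i=W_lY_i^{e_l}$. By (2) and its adjoint,
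$$A_i^*W_m=(Y_i^{e_k})^*L(e_k,e_m),\qquad A_i^*A_j=(Y_i^{e_k})^*Y_j^{e_k}=\delta_{ij}.$$
Let Π be the projection $\sum_{i\in S_k}Y_i^{e_k}(Y_i^{e_k})^*$. Enlarge the common module by a summand $H_{e_k}$ and put
$$W_k=\Big(\sum_{i\in S_k}A_i(Y_i^{e_k})^*\Big)\oplus(1-\Pi).$$
This is an isometry, and $W_k^*W_m=\Pi L(e_k,e_m)$ for $m<k$. By (1), every chain from $e_k$ to $e_m$ has $i_1\in S_k$. Hence $\Pi L(e_k,e_m)=L(e_k,e_m)$, completing the induction.

Let $(w_e)$ be a realization of $L$. For $i\in J_e\cap J_f$, equation (2) gives $(w_eY_i^e)^*(w_fY_i^f)=1$. So the isometries $w_eY_i^e$ and $w_fY_i^f$ coincide, and $U_i$ is well defined. ∎

### 4.2. Approximate extension

Now let $I$ and $\mathcal E\neq\emptyset$ be countable $G$-sets, with $\mathcal E$ malnormal. An *$\mathcal E$-approximation* consists of the following data for each $n\in\mathbb N$:

* a coefficient algebra $B_n$ and a bundle $E^n$ over $I\sqcup\mathcal E$;
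* a normalized kernel $K_n$ over $I$;
* an equivariant family of isometries $\iota^n_{e,i}:E_i^n\to E_e^n$, for $e\in\mathcal E$ and $i\in I$.

We require that $\|(\iota^n_{e,i})^*\iota^n_{e,j}-K_n(i,j)\|\to0$ for all $e,i,j$.

**Lemma 4.3.** *Given an $\mathcal E$-approximation, a finite $F'\subset I\sqcup\mathcal E$ and $\delta>0$, for all large $n$ the kernel $K_n$ extends to a normalized kernel $L_n$ over $I\sqcup\mathcal E$ with $L_n(e,i)=\iota^n_{e,i}$ and $(L_n)_{F'}\ge-\delta$.*

*Proof.* Let $M_n$ be the C\*-algebra of operators on $\bigoplus_xE^n_x$. Represent $\mathcal M=\prod M_n/\bigoplus M_n$ faithfully and unitally on a Hilbert space $\mathcal K$. The algebra $\mathcal M$ contains the coordinate projections $p_x$, the unitaries $g\in G$, and the classes $\iota_{e,i}$ and $k_{ij}$ of the given sequences. We have $k_{ij}=\iota_{e,i}^*\iota_{e,j}$ for every $e$.

Thus $k$ is a positive kernel on the bundle of Hilbert spaces $(p_i\mathcal K)$. Let $(\mathcal H,\pi,V)$ be a realization in which the ranges of the $V_i$ have dense span. There is an equivariant family of isometries $\sigma_e:\mathcal H\to p_e\mathcal K$ with $\sigma_eV_i=\iota_{e,i}$.

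Let $\mathcal D$ be the closed span of the operators $V_iaV_j^*$ with $a\in p_i\mathcal Mp_j$. It is a C\*-algebra normalized by $\pi(G)$. It contains each $V_iV_i^*$, and $\sigma_e\mathcal D\sigma_f^*\subset p_e\mathcal Mp_f$.

We use Arveson's convexity argument for quasicentral approximate units [Ar]. If $(u_\lambda)$ is an approximate unit of $\mathcal D$, then $\pi(g)u_\lambda\pi(g)^*-u_\lambda\to0$ in the weak topology of $\mathcal D$. Taking convex combinations, we find a positive contraction $u\in\mathcal D$ making
$$\|u^{1/2}V_i-V_i\|\quad\text{and}\quad\|\pi(g)u\pi(g)^*-u\|\tag{3}$$
as small as desired for any given finite sets of $i$ and $g$.

Since $G$ is torsion-free and $\mathcal E$ is malnormal, $G$ acts freely on two-element subsets of $\mathcal E$. Choose an ordered representative $(e,f)$ for each orbit and set $L(e,f)=\sigma_eu\sigma_f^*$. Extend by equivariance and adjoints, so that
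$$L(ge,gf)=\sigma_{ge}\,\pi(g)u\pi(g)^*\,\sigma_{gf}^*.$$
Also set $L(e,e)=p_e$, $L(e,i)=\iota_{e,i}$ and $L(i,j)=k_{ij}$.

By (3), we can make $L_{F'}$ arbitrarily close to the sum of two positive matrices. The first is the Gram matrix of the operators $V_i$ and $u^{1/2}\sigma_e^*$. The second is diagonal, with entries $p_e-\sigma_eu\sigma_e^*$ at the indices $e$. So we may arrange that $L_{F'}\ge-\delta/2$.

Lift the entries at the representatives $(e,f)$ to sequences of operators $E^n_f\to E^n_e$, and extend by equivariance and adjoints. With the prescribed remaining entries, this defines kernels $L_n$ satisfying $(L_n)_{F'}\ge-\delta$ for large $n$. ∎

## 5. Solving the switch conditions

This section and the next prove the inductive step.

**Theorem 5.1.** *Let an admissible group $G$ act cocompactly and without inversions on a tree $T$ whose edge set $\mathcal E$ is malnormal. Suppose that all vertex and edge stabilizers are quasiconvex and have (U) and (P). Then $G$ has (U) and (P).*

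We may assume that $T$ has an edge. Orient the edges invariantly. Fix a cofinite qc $G$-set $I$, a finite $F\subset I$, and a vertex $v_0$.

Each $G_i$ is finitely generated. So we can choose an equivariant family of nonempty subtrees $T_i$ such that $G_i$ acts cocompactly on $T_i$, and $v_0\in T_i$ for all $i\in F$. For a vertex or edge $x$, put
$$I_x=\{i\in I:x\in T_i\}.$$
The relation $x\in T_i$ is cofinite, so $I_x$ is a cofinite qc $G_x$-set. Let $\mathcal E_v$ be the set of edges at $v$.

Lemma 4.1 applies to the group $G_v$, the set $I_v$ and the family $(I_e)_{e\in\mathcal E_v}$. Choose a window Ω in $I$ containing $F\times F$ and the windows so obtained for orbit representatives $v$. By Lemma 2.1,
$$\Omega_x=\Omega\cap(I_x\times I_x)$$
is a window for $G_x$. Fix a constant $c$ that works in Lemma 3.1 for all $(G_x,I_x,\Omega_x)$, and that gives periodic kernels on bundles of finite type.

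**Proposition 5.2.** *Given an $\mathcal E$-approximation and $\varepsilon>0$, for all large $n$ there is a positive normalized kernel $K'$ over $I$ that is ε-close to $K_n$ on $F\times F$. If the bundles $E^n$ have finite type, we may require that $K'$ restrict to a periodic $G_e$-kernel on each $I_e$.*

*Proof.* Choose a small $\theta>0$ with $c\theta\le1$, and put $t=\sqrt{2\theta}+\sqrt{c\theta}$. We take $n$ large and omit it from the notation.

*Step 1: realizations at the vertices.* Apply Lemma 4.3, with $F'$ and δ supplied by (U) for the $G_v$-sets $I_v\sqcup\mathcal E_v$, where $v$ runs over orbit representatives. Then (U) gives $G_v$-realizations by isometries $V_i^v$ ($i\in I_v$) and $W_e^v$ ($e\in\mathcal E_v$) such that
$$\|(V_i^v)^*V_j^v-K(i,j)\|\le\theta\quad((i,j)\in\Omega_v),$$
$$\|(W_e^v)^*V_i^v-\iota_{e,i}\|\le\theta\quad(e\in\mathcal E_v,\ i\in I_e).$$
These conditions involve only finitely many orbits of pairs. The second implies $\|V_i^v-W_e^v\iota_{e,i}\|\le\sqrt{2\theta}$.

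By Lemma 3.1 there is a realization $Z^v$ whose Gram kernel equals $c\theta\mathbf 1+K-\operatorname{Gr}V^v$ on $\Omega_v$. Put $R^v=V^v\oplus Z^v$, and call its module $H_v$. Then
$$\operatorname{Gr}R^v=K+c\theta\mathbf 1\ \text{ on }\Omega_v,\qquad\|R_i^v\|\le2,\qquad\|R_i^v-W_e^v\iota_{e,i}\|\le t\quad(i\in I_e).\tag{4}$$

*Step 2: a correction at each edge.* Let $e$ run from $v$ to $v'$. Amalgamate $H_v$ and $H_{v'}$ along their complemented copies of $E_e$. This gives a $G_e$-module $H_e$ and equivariant isometries $u_v,u_{v'}$ into it with $u_vW_e^v=u_{v'}W_e^{v'}$. For $i\in I_e$, define $s_i$ and $d_i$ by
$$u_vR_i^v=s_i+d_i,\qquad u_{v'}R_i^{v'}=s_i-d_i.$$
By (4), $\|s_i\|\le2$ and $\|d_i\|\le t$. Put
$$X_i^{v}=s_i-d_i/t,\qquad X_i^{v'}=s_i+d_i/t.$$
These operators have norm at most $3$. On $I_e\times I_e$ we have
$$\operatorname{Gr}X^{v'}-\operatorname{Gr}X^v=t^{-1}(\operatorname{Gr}R^v-\operatorname{Gr}R^{v'}),$$
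and this vanishes on $\Omega_e$ by (4).

Let ρ be the orthogonal $2\times2$ reflection that fixes $(1,\sqrt t)$ and negates the perpendicular vector $(1,-1/\sqrt t)$. Acting on $H_e\oplus H_e$, it exchanges
$$(u_vR_i^v,\ \sqrt t\,X_i^v)\quad\text{and}\quad(u_{v'}R_i^{v'},\ \sqrt t\,X_i^{v'}).\tag{5}$$
So adding the small summands $\sqrt t\,X$ makes the two sides of $e$ match exactly.

*Step 3: extending the corrections to the vertices.* By Lemma 3.1 for $G_e$, there is a realization $Z^e$ over $I_e$, in a module $H_e'$, whose Gram kernel equals $9c\mathbf 1-\operatorname{Gr}X^v$ on $\Omega_e$. For both endpoints $z$ of $e$, the realization
$$Y^{z,e}=(9c)^{-1/2}(X^z\oplus Z^e)$$
then has Gram kernel $\mathbf 1$ on $\Omega_e$.

Apply Proposition 4.2 at each vertex $z$. We obtain a $G_z$-realization $U^z$ over $I_z$ and equivariant isometries $w_{z,e}$ with $U_i^z=w_{z,e}Y_i^{z,e}$ for $i\in I_e$. Each $U_i^z$ is an isometry or zero. Put
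$$\widetilde R^z=R^z\oplus\sqrt{9ct}\,U^z,$$
and call its module $\widetilde H_z$.

For an endpoint $z$ of $e$, consider the contraction
$$A_z=u_z\oplus w_{z,e}^*:\widetilde H_z\to H_e\oplus H_e\oplus H_e'.$$
For $i\in I_e$ it satisfies
$$A_z\widetilde R_i^z=(u_zR_i^z,\ \sqrt t\,X_i^z,\ \sqrt t\,Z_i^e),\qquad A_z^*A_z\widetilde R_i^z=\widetilde R_i^z.\tag{6}$$
Define $\tau(v,v')=A_v^*(\rho\oplus1)A_{v'}$ and $\tau(v',v)=\tau(v,v')^*$. These form an equivariant family of contractions. By (5) and (6),
$$\tau(v,v')\widetilde R_i^{v'}=\widetilde R_i^v,\qquad\tau(v',v)\widetilde R_i^v=\widetilde R_i^{v'}\qquad(i\in I_e).\tag{7}$$

*Step 4: gluing.* Extend τ to a normalized kernel on the vertices of $T$ by multiplying along geodesics. This standard Markov kernel is positive. To see this, build isometries $j_v$ with Gram kernel τ on a finite subtree by adding one leaf at a time. For a new leaf $v'$ attached at $v$, take
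$$j_{v'}=j_v\tau(v,v')\oplus\big(1-\tau(v,v')^*\tau(v,v')\big)^{1/2}.$$

Now let $(j_v)$ be a $G$-realization of τ. For adjacent vertices $v,v'$ of $T_i$, put $\Delta=j_v\widetilde R_i^v-j_{v'}\widetilde R_i^{v'}$. Expanding and using (7) gives $\Delta^*\Delta=0$. Since $T_i$ is connected, the operator $j_v\widetilde R_i^v$ is independent of $v\in T_i$. These operators form a $G$-realization over $I$.

Its Gram kernel is $(c\theta+9ct)$-close to $K$ on $F\times F\subset\Omega_{v_0}$. Its diagonal entries are scalars in $[1,1+c\theta+9ct]$. Normalizing gives the required $K'$ if θ is small enough.

Finally, suppose the bundles have finite type. By Lemma 3.2 and rescaling, the realizations $(V^v,W^v)$ in Step 1 may be taken finite-dimensional with finite image. By the choice of $c$, so may $Z^v$ and $Z^e$. Then $H_e\oplus H_e\oplus H_e'$ is a finite-dimensional representation of $G_e$ with finite image. By (6), $K'$ is periodic on $I_e$. ∎

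**Proof of (U) in Theorem 5.1.** Suppose (U) fails for $I,F,\varepsilon$. Let $(F_n)$ be an increasing exhaustion of $I$ by finite sets. There are normalized kernels $K_n$ with $(K_n)_{F_n}\ge-1/n$, none of which is ε-close on $F\times F$ to a positive normalized kernel.

For each orbit representative $e$, apply (U) for $G_e$ to the qc $G_e$-set $I$. A diagonal argument gives positive normalized $G_e$-kernels whose differences from $K_n$ tend to zero at every pair. Their realizations, translated by $G$, provide modules $E_e^n$ and isometries $\iota_{e,i}^n$ forming an $\mathcal E$-approximation. This contradicts Proposition 5.2. ∎

## 6. Integral weights

**Proof of (P) in Theorem 5.1.** It suffices to treat scalar kernels, meaning kernels on the constant bundle $\mathbb C$. Indeed, a bundle of finite type embeds isometrically and equivariantly in a bundle $(\ell^2(\widetilde I_i))$, where the $\widetilde I_i$ are the fibres of a finite-to-one $G$-map $\widetilde I\to I$. Extend a positive kernel by zero on the orthogonal complements, approximate the resulting scalar kernel on $\widetilde I$, and compress. By adding a small multiple of $\mathbf 1$ and rescaling, we may also assume that the kernel is normalized.

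So let $K$ be a positive normalized scalar kernel on $I$. Fix a finite $F\subset I$ and $\eta>0$, and use the notation of Section 5.

*Step 1: periodicity along edges.* Let $(F_n)$ be an increasing exhaustion of $I$ by finite sets. Apply (P) for $G_e$ to the restriction of $K$ to $G_eF_n$, and rescale the resulting vectors to have norm one. Send all remaining indices to a unit vector in an additional trivial summand. This gives an $\mathcal E$-approximation of finite type with $K_n=K$.

By Proposition 5.2, there is a positive normalized kernel $K'$ that is η-close to $K$ on $F\times F$ and periodic on each $I_e$. Let $(\xi_i)$ be the unit vectors of a realization of $K'$. The stabilizer of $\xi_i$ contains $G_i$. By periodicity, it also contains a finite-index subgroup of $G_e$ for every edge $e$ of $T_i$.

*Step 2: reduction to finitely many switch conditions.* We enlarge stabilizers as in [MM]. Fix an orbit representative $i$. Suppose $Q$ is quasiconvex with $G_i\le Q\le\operatorname{Stab}(\xi_i)$, and let $e$ be an edge of $T_i$. The subgroup $G_e$ is malnormal, and $Q\cap G_e$ is separable. By (F4), there is therefore a finite-index subgroup $C'\le G_e$ fixing $\xi_i$ such that $\langle Q,C'\rangle$ is quasiconvex.

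Start with $Q=G_i$, and do this once for each of the finitely many $G_i$-orbits of edges of $T_i$. We obtain a quasiconvex subgroup $Q_i\ge G_i$ that fixes $\xi_i$ and meets $G_e$ in finite index for every edge $e$ of $T_i$.

Let $\bar I=\bigsqcup G/Q_i$, the union being over orbit representatives. Then $K'$ is the pullback of a positive kernel $\bar K$ under the natural map $I\to\bar I$. The image $\bar I_v$ of $I_v$ is a cofinite qc $G_v$-set, and the image $\bar I_e$ of $I_e$ is *finite*.

Hence some window in $\bar I_v$ contains the image of $\Omega_v$ and all the sets $\bar I_e\times\bar I_e$ with $e\in\mathcal E_v$. By Lemma 3.2 for $G_v$, the kernel $\bar K+\eta\mathbf 1$ agrees on this window with a periodic kernel. Pulling back gives an equivariant family of periodic $G_v$-kernels $K^v$ on $I_v$. Each $K^v$ is η-close to $K'$ on $\Omega_v$, and
$$K^v=K^{v'}\ \text{ on }I_e\times I_e\quad\text{whenever $e$ joins $v$ to $v'$.}\tag{8}$$

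*Step 3: weights.* By separability, there is a finite-index normal subgroup $N\le G$ such that each $N_v=N\cap G_v$ acts trivially in a realization of $K^v$.

Let $(\gamma_i^v)_{i\in I_v}$ be a circularly symmetric complex Gaussian family with $\mathbb E[\overline{\gamma_i^v}\gamma_j^v]=K^v(i,j)$. Its law is determined by $K^v$, and it is almost surely constant on $N_v$-orbits. All variances equal $1+\eta$. Choose a Borel map $q$ from $\mathbb C$ to a finite set $\Sigma\subset\mathbb C$, with $q(\gamma_i^v)$ so close to $\gamma_i^v$ in $L^2$ that
$$\big|\mathbb E[\overline{q(\gamma_i^v)}\,q(\gamma_j^v)]-K^v(i,j)\big|\le\eta\qquad\text{for all $v$ and all }i,j\in I_v.$$

A *pattern at $v$* is an $N_v$-invariant function $\omega:I_v\to\Sigma$. There are finitely many. Let $p_v(\omega)$ be the probability that $(q(\gamma_i^v))_i=\omega$. By (8), these weights satisfy the switch conditions
$$\sum_{\omega|_{I_e}=\alpha}p_v(\omega)=\sum_{\omega'|_{I_e}=\alpha}p_{v'}(\omega')\tag{9}$$
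for every edge $e$ joining $v$ to $v'$ and every $\alpha:I_e\to\Sigma$.

Modulo $N$, there are finitely many variables and finitely many nontrivial equations (9). The $N$-invariant nonnegative solutions with total weight one at each vertex therefore form a rational polytope. Rational points are dense in it. So there are $N$-invariant nonnegative integers $m_v(\omega)$ satisfying (9), with a common total $M$ at every vertex, such that $m_v(\omega)/M$ is as close as we wish to $p_v(\omega)$.

*Step 4: realization by matchings.* This is the construction of [Ka]. Put
$$X_v=\{(\omega,k):\omega\text{ a pattern at }v,\ 1\le k\le m_v(\omega)\}.$$
The group $N$ acts on $\bigsqcup_vX_v$, and $N_v$ acts trivially on $X_v$. By (9), for each edge $e$ there is a bijection $X_v\to X_{v'}$ preserving the restrictions of patterns to $I_e$. Choose one for each $N$-orbit of edges and translate. This is consistent because $N\cap G_e$ acts trivially on both sets.

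Since $T$ is a tree, these bijections identify all the $X_v$ with a single $N$-set $X$ of cardinality $M$. For $i\in I$ and $x\in X$, let $f_i(x)$ be the value at $i$ of the pattern of $x$ at any vertex of $T_i$. This does not depend on the vertex, and $f_{ni}(nx)=f_i(x)$ for $n\in N$. Thus
$$K^N(i,j)=\frac1M\sum_{x\in X}\overline{f_i(x)}f_j(x)$$
is a periodic $N$-kernel. If the rational approximation is fine enough, $K^N$ is $2\eta$-close to $K^v$ on $I_v\times I_v$ for every $v$. Since $gF\times gF\subset\Omega_{gv_0}$, it is then $4\eta$-close to $K$ on $G(F\times F)$.

Average the translates of $K^N$ over $G/N$. The result is a periodic $G$-kernel, realized in the representation induced from $\ell^2(X)$, and it is $4\eta$-close to $K$ on $F\times F$. ∎

## 7. Proofs of the main results

**Proposition 7.1.** *Every cubulated hyperbolic group Γ has a finite-index admissible subgroup with (U) and (P).*

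*Proof.* Let $\Gamma_0$ be the finite-index subgroup given by (F1). It is admissible. Its hyperplane stabilizers are quasiconvex, since they act cocompactly on convex subsets.

Let $C$ be the stabilizer of a hyperplane in a finite set of orbit representatives. By (F2), there are finitely many double cosets $CgC\ne C$ with $C\cap gCg^{-1}\ne1$. By separability, choose a finite-index normal subgroup $G\le\Gamma_0$ such that $g\notin GC$ for all these $C$ and $g$. Then every $G$-orbit of hyperplanes is a malnormal $G$-set.

Each such orbit consists of disjoint hyperplanes, so it is the edge set of a dual tree. Call these trees $T^1,\dots,T^m$. The group $G$ acts on them cocompactly and without inversions, and all stabilizers are quasiconvex by (F3).

The combinatorial distance between two vertices of the cube complex is the sum of the distances between their images in the trees. So a subgroup of $G$ fixing a vertex in every tree has bounded orbits in the cube complex, and is trivial.

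We show by induction on $k$ that every quasiconvex $H\le G$ fixing a vertex in each of $T^{k+1},\dots,T^m$ has (U) and (P). For $k=0$, the group $H$ is trivial. For $k>0$, the finitely generated group $H$ acts cocompactly on a subtree of $T^k$. Its vertex and edge stabilizers are quasiconvex and satisfy the inductive hypothesis, so Theorem 5.1 applies. Finally take $k=m$ and $H=G$. ∎

**Proof of Theorem A.** Let $G\le\Gamma$ be as in Proposition 7.1. View Γ as a cofinite free $G$-set, with a set $R$ of orbit representatives. A function $\varphi:\Gamma\to B$ with $\varphi(g^{-1})=\varphi(g)^*$ gives a kernel $K_\varphi(x,y)=\varphi(x^{-1}y)$ on the constant bundle $B$. Conversely, a positive $G$-kernel $K'$ gives a function
$$\varphi'(g)=\frac1{|R|}\sum_{r\in R}K'(r,rg).\tag{10}$$
It is positive definite, because $\varphi'(x^{-1}y)=|R|^{-1}\sum_rK'(rx,ry)$. Let $S\subset\Gamma$ be finite and put $F=R\cup RS$. If $K'$ is ε-close to $K_\varphi$ on $F\times F$, then φ′ is ε-close to φ on $S$.

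*Property FD.* Let φ be scalar and positive definite. By (P) we may take $K'$ periodic. Then φ′ factors through a finite quotient of Γ.

*The lifting property.* Let $\psi:C^*(\Gamma)\to B/J$ be ucp. Given $S$ and ε, take $F'$ and δ from (U). Choose lifts $s(g)\in B$ of $\psi(g)$ with $s(1)=1$ and $s(g^{-1})=s(g)^*$. The negative part of the matrix $[s(x^{-1}y)]_{x,y\in F'}$ has entries in $J$. For $z$ far enough along an approximate unit of $J$, the function
$$\varphi(1)=1,\qquad\varphi(g)=(1-z)s(g)(1-z)\quad(g\ne1)$$
therefore satisfies $(K_\varphi)_{F'}\ge-\delta$. It still lifts $\psi|_\Gamma$.

By (U) and (10), φ is ε-close on $S$ to a positive definite function φ′ with $\varphi'(1)=1$. This function extends to a ucp map $C^*(\Gamma)\to B$. Hence ψ is a point-norm limit of liftable ucp maps. By Arveson's theorem [Ar], the liftable ucp maps from a separable C\*-algebra to $B/J$ form a point-norm closed set. So ψ lifts. ∎

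**Proof of Theorem B.** For $m\ge2$, let $q_m:A_\Theta\to\Gamma_m$ be the quotient by the $m$-th powers of the standard generators. Then $\Gamma_m$ is a graph product of finite groups, so it is cubulated. It is hyperbolic because Θ has no induced square [Me]. By Theorem A it has the LP and FD.

Choose a Borel map $h_m$ from the unit circle to the $m$-th roots of unity with $|h_m(z)-z|\le4/m$. Let π be a unitary representation of $A_\Theta$. Borel functional calculus preserves commutation, so the unitaries $h_m(\pi(a))$, for standard generators $a$, define a representation $\pi_m$ of $\Gamma_m$ inside $\pi(A_\Theta)''$. It satisfies
$$\|\pi_m(q_m(g))-\pi(g)\|\le4|g|/m.\tag{11}$$
So every positive definite function on $A_\Theta$ is a limit of positive definite functions pulled back from the groups $\Gamma_m$. This proves FD.

For the LP we use Pisier's criterion [Pi]. A separable C\*-algebra $A$ has the LP if and only if, for every family of C\*-algebras $(D_k)$, the natural map
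$$\Big(\prod_kD_k\Big)\otimes_{\max}A\longrightarrow\prod_k(D_k\otimes_{\max}A)$$
is isometric.

Let $D$ be any C\*-algebra, and let $x=\sum d_g\otimes g$ be a finite sum with $d_g\in D$ and $g\in A_\Theta$. A representation of $D$ commuting with π also commutes with $\pi_m$. So (11) gives
$$\|(\mathrm{id}\otimes q_m)x\|_{\max}\le\|x\|_{\max}\le\|(\mathrm{id}\otimes q_m)x\|_{\max}+\frac4m\sum_g|g|\,\|d_g\|.$$
Take $D=\prod D_k$, and let $x_k$ be the coordinates of $x$. Pisier's criterion for $C^*(\Gamma_m)$ yields
$$\|x\|_{\max}\le\sup_k\|x_k\|_{\max}+\frac4m\sum_g|g|\,\|d_g\|.$$
Letting $m\to\infty$ verifies the criterion for $C^*(A_\Theta)$. ∎

**Proof of Corollary C.** Part 1 follows from [FW, Theorem 1.1], which gives this conclusion for every group that is LLP and RFD.

For part 2, let π be a unitary representation of $\mathbf G$. It is contained in $\pi\otimes L^2(\mathbf G/\Gamma)\cong\operatorname{Ind}_\Gamma^{\mathbf G}(\pi|_\Gamma)$. By FD, $\pi|_\Gamma$ is weakly contained in $\bigoplus\ell^2(\Gamma/\Gamma')$. Induction preserves weak containment, and the claim follows. ∎
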